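\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title[Absolute continuity of SRB measures]{Absolute continuity of SRB measures for inhomogeneous baker's transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider piecewise affine skew products on $[0,1)\times\F$, where $\F=\R$ or $\C$, which act on the fibres by maps $y\mapsto\gamma_iy+\phi_i$. Assume that the coefficients are algebraic and that the ratios $\gamma_i$ generate a non-discrete group, not contained in $\R$ when $\F=\C$. We prove that the SRB measure is absolutely continuous as soon as the entropy of the fibre maps exceeds their rate of volume contraction, and singular when it is smaller. This establishes the conjectured threshold for absolute continuity for the corresponding self-similar measures on the line and in the plane. Exact overlaps are allowed, and the ratios need not be close to $1$.
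\end{abstract}

\maketitle

\section{Introduction}
Let $\F$ be $\R$ or $\C$, and let $d=\dim_\R\F$. Cut $[0,1)$ into $b\ge2$ intervals $[a_i,a_i+p_i)$ with $p_i>0$. The subject of this paper is the skew product
\begin{equation}\label{Map}
T:[0,1)\times\F\to[0,1)\times\F,\qquad
T(x,y)=\Big(\frac{x-a_i}{p_i},\ \gamma_iy+\phi_i\Big)
\end{equation}
for $x\in[a_i,a_i+p_i)$, where $\gamma_i\in\F\setminus\{0\}$ and $\phi_i\in\F$. Write $f_i(y)=\gamma_iy+\phi_i$. We always assume that the fibres are contracted on average:
$$\chi:=-\sum_ip_i\log|\gamma_i|>0 .$$
Then there is a unique probability measure $\nu$ on $\F$ with $\nu=\sum_ip_if_i\nu$, called the \emph{self-similar measure}. The SRB measure of $T$ is $\omega=\mathrm{Leb}\times\nu$.

Let $i_1,i_2,\dots$ be independent letters with law $(p_i)$, and let $H$ denote Shannon entropy. The \emph{entropy} of the fibre maps is
$$h=\lim_{n\to\infty}\frac1nH(f_{i_1}\circ\dots\circ f_{i_n})=\inf_{n\geq1}\frac1nH(f_{i_1}\circ\dots\circ f_{i_n}).$$
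If there are no exact overlaps, that is, if distinct words of equal length give distinct maps, then $h=-\sum p_i\log p_i$. In that case $h-d\chi=\int\log|\det DT|\,d\omega$, so $h>d\chi$ says that $T$ expands volume on average.

\begin{mainthm}
Let all $\gamma_i$ and $\phi_i$ be algebraic. Assume that the group generated by the $\gamma_i$ is not discrete in $\F\setminus\{0\}$ and, if $\F=\C$, that some $\gamma_i$ is not real.
\begin{enumerate}
\item[(i)] If $h<d\chi$, then $\omega$ and $\nu$ are singular.
\item[(ii)] If $h>d\chi$, then $\omega$ and $\nu$ are absolutely continuous.
\end{enumerate}
\end{mainthm}

Part (i) is classical, and the result is part (ii). On the line, the hypothesis on the group just says that some quotient $\log|\gamma_i|/\log|\gamma_j|$ is irrational. Theorem A below also allows most transcendental translations, and it gives a modulus of continuity in $L^1$ for the density. Here is a family in which the answer is complete and explicit.

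\begin{cor}
Let $\gamma_1,\gamma_2\in(0,1)$ be multiplicatively independent rational numbers whose numerators, in lowest terms, have a common prime factor. The self-similar measure of $\{\gamma_1y,\ \gamma_2y+1\}$ with weights $(\frac12,\frac12)$ is absolutely continuous if and only if $\gamma_1\gamma_2>\frac14$.
\end{cor}

For instance, it is absolutely continuous for $(\gamma_1,\gamma_2)=(\frac23,\frac25)$. It is also absolutely continuous for $(\frac n{n+1},\frac n{n+2})$ for every $n\ge3$; this family was treated in \cite{KK} for sufficiently large $n$.

\medskip
{\bf Historical remarks.}
For two branches of equal length and equal ratio $\gamma>\frac12$, the map \eqref{Map} is the fat baker's transformation of Alexander and Yorke \cite{AY}, and $\nu$ is a Bernoulli convolution. It is singular when $1/\gamma$ is a Pisot number \cite{Erdos39}, and further singular parameters were found recently \cite{OA2}. It is absolutely continuous for almost every $\gamma$ \cite{Solomyak}, and in fact outside a set of dimension zero \cite{Shmerkin}. Tsujii \cite{Tsujii} introduced the smooth analogue $(x,y)\mapsto(bx,\gamma y+\phi(x))$ and proved absolute continuity for generic $\phi$ when $b\gamma>1$. Ren \cite{Ren} computed the dimension of its SRB measure for every analytic $\phi$, by Hochman's method \cite{Hochman}. Our starting point is the question recalled in \cite{Ren}: when does expansion of volume give a density, and not only full dimension, for a \emph{given} map?

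For self-similar measures on the line the dimension is $\min\{1,h/\chi\}$. For algebraic coefficients this comes from \cite{Hochman}, and a proof for arbitrary contractions is given in \cite{OA1}. Absolute continuity is much less understood. With unequal ratios it was obtained for typical parameters in special regions \cite{Neun,NW}, and then for typical parameters in the whole supercritical region on the line \cite{SSS}. Such results do not apply to any given system.

Explicit absolutely continuous Bernoulli convolutions were found by Garsia \cite{Garsia}, Varj\'u \cite{Varju} and Kittle \cite{Kittle}; see also \cite{KK2}. The work closest to ours is that of Kittle and Kogler \cite{KK}, which gave the first explicit inhomogeneous examples on the line and in the plane. Their criterion is
$$h/\chi>C\big(\max\{1,\log(S/h)\}\big)^2,$$
where $S$ is a separation rate and $C$ is a large constant. It forces the ratios to be close to $1$. They record the folklore conjecture that $h/\chi>d$ should be enough \cite[Conjecture 1.3]{KK}. The Main Theorem proves this conjecture for algebraic systems on the line, and for orientation-preserving ones in the plane, whenever the linear parts generate a non-discrete group.

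Non-discreteness is essential to our proof. Thus the classical Bernoulli convolutions are not covered. Neither are transcendental ratios or the critical case $h=d\chi$.

\medskip
{\bf Organization.}
Section \ref{sec:main} states Theorem A and derives the Main Theorem from it. Section \ref{sec:pre} collects preliminaries and splits the random series into two parts. In Section \ref{sec:flat} we show that one part has full dimension. In Section \ref{sec:fixed} we study the Fourier transform of the other part at a fixed frequency, and in Section \ref{sec:count} we count frequencies. Section \ref{sec:proof} combines these estimates.

\section{Main findings and proof of Main Theorem}\label{sec:main}

\subsection{Theorem A}
A finite-dimensional $\Q$-subspace $V\subset\F$ with basis $y_1,\dots,y_m$ is called \emph{Diophantine} if there is $D$ such that
$$|n_1y_1+\dots+n_my_m|\ge(2\max_l|n_l|)^{-D}\qquad\text{for all }(n_l)\in\Z^m\setminus\{0\}.$$
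This property does not depend on the basis, and it passes to subspaces.

\begin{definition}
The system $(f_i)$ satisfies the \emph{condition (H)} if
\begin{enumerate}
\item[(H1)] the $\gamma_i$ are algebraic, they generate a multiplicative group of rank at least $2$, and they are not all real if $\F=\C$;
\item[(H2)] with $\K=\Q(\gamma_1,\dots,\gamma_b)$, the space $V=\sum_i\K\phi_i$ is Diophantine.
\end{enumerate}
\end{definition}

By Liouville's inequality, (H2) holds when the $\phi_i$ are algebraic. By the Borel--Cantelli lemma it also holds for almost every $(\phi_i)$.

\begin{thmA}
Assume the condition (H) and $h>d\chi$. Then $\nu$ has a density $g$, and for every $A>0$
$$\int_\F|g(x+y)-g(x)|\,dx=O\big((\log1/|y|)^{-A}\big)\qquad\text{as }y\to0.$$
\end{thmA}

Let us describe the proof. Full dimension says that the first $n$ terms of the random series are almost uniformly spread, in the sense of entropy, down to their natural resolution. The main step shows that this persists over $u=n/\Theta$ further scales, with a loss of entropy that is smaller than $u$ by any prescribed power of $\Theta$. Many disjoint blocks of the series act on a given scale, and their smoothing effects multiply. This turns the main step into absolute continuity.

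For the main step we condition on the ratios of short blocks. The series becomes a sum $Y+U$ of independent variables, and $Y$ has full dimension. Polynomial Fourier decay for $U$ would finish the proof, but we have no such estimate. Instead we attach a penalty $\Pi(\xi)$ to each frequency. It measures the complexity of the sequence of lattice points nearest to $\xi$ times the successive products of ratios. We prove two estimates.
\begin{itemize}
\item For a fixed frequency and random ratios, $\E\,|\widehat U(\xi)|^2e^{\Pi(\xi)}$ is bounded. Here non-discreteness is used.
\item For fixed typical ratios, few frequencies have a small penalty. Here supercriticality is used, through the product formula.
\end{itemize}
The Cauchy--Schwarz inequality joins the two.

Several ingredients are borrowed. The conditioning on ratios comes from \cite{GSSY,SSS}. Playing a factor of full dimension against a Fourier estimate is Shmerkin's idea \cite{Shmerkin}, and coding frequencies by nearest integers goes back to Erd\H os \cite{Erdos40}. Summing variances and multiplying the gains of disjoint blocks are taken from \cite{Varju,Kittle,KK}. Lemma \ref{lem:places} is a form of the bound of entropy by Mahler measure, see \cite{BV}. Lemmas \ref{lem:hit} and \ref{lem:event} are modelled on Tao's analysis of a random walk leaving a large ``triangle'' \cite[Section 7]{Tao}. The new points are the penalty, the counting in Section \ref{sec:count}, and their use to reach the threshold $h>d\chi$.

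\subsection{Proof of Main Theorem}
\begin{proof}[Proof of the Main Theorem]
The system $(T,\mathrm{Leb}\times\nu)$ is a factor of a two-sided Bernoulli shift, so it is ergodic. For almost every $x$, the orbits of any two points of $\{x\}\times\F$ approach each other. Hence Lebesgue almost every point is generic for $\omega=\mathrm{Leb}\times\nu$, and it suffices to study $\nu$.

For (i), fix $\eps>0$ and $k$ with $H(f_{i_1}\circ\dots\circ f_{i_k})\le k(h+\eps)$. By the law of large numbers, with probability tending to $1$ the map $f_{i_1}\circ\dots\circ f_{i_{mk}}$ lies in a fixed set of at most $e^{mk(h+2\eps)}$ maps, each of ratio at most $e^{-mk(\chi-\eps)}$. The images of the ball $B(0,m)$ under these maps cover a set of $\nu$-measure $1-o(1)$. Its volume is $O(m^de^{mk(h-d\chi+4\eps)})$, which tends to $0$ for small $\eps$.

For (ii), note that a finitely generated subgroup of $\F\setminus\{0\}$ of rank one that contains a contraction is discrete. So (H) holds, and Theorem A applies.
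\end{proof}

\begin{proof}[Proof of the Corollary]
Let $p$ be the common prime. The two maps send $\Z_p$ injectively into the disjoint sets $p\Z_p$ and $1+p\Z_p$. So there are no exact overlaps, and $h=\log2$. Also $\chi=-\frac12\log(\gamma_1\gamma_2)$, and $\gamma_1\gamma_2\ne\frac14$ because $p$ divides its numerator.
\end{proof}

\section{Preliminaries}\label{sec:pre}
From now on we assume (H) and $h>d\chi$. The letters $c,C$ denote positive constants that depend only on the system, unless we say otherwise.

\subsection{Smoothness at a scale}
Let $\tr$ be the trace from $\F$ to $\R$, and put $\widehat\mu(\xi)=\int e^{2\pi i\tr(\xi x)}d\mu(x)$. Let $Z$ be a standard Gaussian vector in $\F$, independent of everything else, and let $G_s$ be the density of $e^{-s}Z$. For a random variable $X$ with law $\mu$, put $\varrho=\mu*G_s$ and
$$\hh_s(X)=-\int\varrho\log\varrho,\quad
J_s(X)=e^{-2s}\int\frac{|\nabla\varrho|^2}{\varrho},\quad
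\tau_s(X)=e^{-s}\int|\nabla\varrho| .$$
Let $\beta_s(X)$ be the supremum of $\|F*\mu\|_\infty$ over all $F$ with $\|F\|_\infty\le1$ whose spectrum lies in $\{e^{s-1}\le|\xi|\le e^{s+1}\}$. A notation such as $\tau_s(X|\G)$ denotes the random quantity obtained from the conditional law of $X$.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item If $X$ is bounded, then $\frac d{ds}\hh_s(X)=-J_s(X)$.
\item $\tau_s^2\le J_s\le d$ and $J_s\le C\tau_s^{2/3}$.
\item $\tau_s$ and $\beta_s$ are convex functions of the law. If $X,X'$ are independent, then $\tau_s(X+X')\le\tau_s(X)$ and $\beta_s(X+X')\le\beta_s(X)\beta_s(X')$.
\item $\beta_s\le1$ and $\beta_s(\gamma X+y)=\beta_{s+\log|\gamma|}(X)$.
\item If $|s'-s|\le B$, then $\beta_{s'}\le C(B)\,\tau_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is de Bruijn's identity. For (2), use $e^{-s}\nabla\varrho/\varrho=-\E[Z\,|\,X+e^{-s}Z]$, the Cauchy--Schwarz inequality, and H\"older's inequality
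$$\int|\nabla\varrho|^2/\varrho\le\Big(\int|\nabla\varrho|\Big)^{2/3}\Big(\int|\nabla\varrho|^4/\varrho^3\Big)^{1/3}.$$
Parts (3) and (4) follow from the definitions. For (5) we may take $s=0$. Choose Schwartz functions $k_l$ such that the Fourier transform of $\sum_lk_l*\partial_lG_0$ equals $1$ on a neighbourhood of $\{e^{-B-1}\le|\xi|\le e^{B+1}\}$. Then $F*\mu=\sum_lF*k_l*\partial_l\varrho$.
\end{proof}

The next comparison is standard.

\begin{lemma}\label{lem:L2}
Let $\mu$ be a finite positive measure on $\F$, and let $I$ run over a grid of cubes of side $e^{-s}$. The following quantities agree up to absolute constant factors:
$$\sup_{\xi_0}\int_{B(\xi_0,e^s)}|\widehat\mu|^2,\qquad\int_{B(0,e^s)}|\widehat\mu|^2,\qquad e^{ds}\sum_I\mu(I)^2,\qquad\|\mu*G_s\|_2^2 .$$
\end{lemma}
\begin{proof}
Take $s=0$. If $\psi$ is a Schwartz function with $\psi\ge0$ and $\psi\ge c$ on $B(0,2)$, then $\iint\psi(x-y)\,d\mu\,d\mu$ is comparable to $\sum_I\mu(I)^2$. A Gaussian $\psi$ handles the last quantity. It also bounds the first from above, after majorizing the indicator of the ball by a Gaussian. A function $\psi$ with spectrum in $B(0,1)$ bounds the second from below.
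\end{proof}

\subsection{Places of $\K$}
Relabel the maps so that $\gamma_1\neq1$, and conjugate by a translation so that $\phi_1=0$. The new translations lie in $V$, so (H) is preserved. Since $h>0$, some $\phi_i$ is non-zero.

Let $v_0$ be the place of $\K$ given by the inclusion $\K\subset\F$. Its completion is $\F$, by (H1). For each place $v$, let $n_v$ be the local degree and put $\lambda_v=\sum_ip_i\log|\gamma_i|_v$. The product formula gives $\sum_vn_v\lambda_v=0$, while $n_{v_0}\lambda_{v_0}=-d\chi<0$. So we can fix a place $v_+\ne v_0$ with $\lambda_{v_+}>0$.

\begin{lemma}\label{lem:places}
At least one of the following holds:
\begin{enumerate}
\item[(a)] there is a place $v_-\ne v_0$ with $\lambda_{v_-}<0$;
\item[(b)] two of the $\phi_i$ are linearly independent over $\K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that both fail. After rescaling, all $\phi_i$ lie in $\K$. Let $S$ be a finite set of places, containing the infinite ones, outside which the $\gamma_i$ are units and the $\phi_i$ are integral. Then $x_n=f_{i_1}\circ\dots\circ f_{i_n}(0)$ is an $S$-integer. With probability tending to $1$ we have $|x_n|_v\le e^{n(\max\{\lambda_v,0\}+\eps)}$ for all $v\in S$. Since (a) fails, $\sum_vn_v\max\{\lambda_v,0\}=d\chi$. So the number of $S$-integers obeying these bounds is $O(e^{n(d\chi+C\eps)})$. The product $\gamma_{i_1}\cdots\gamma_{i_n}$ takes at most $(n+1)^b$ values. Hence $h\le d\chi+C\eps$ for every $\eps>0$, a contradiction.
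\end{proof}

In case (a) let $\Phi=\{(\gamma_1-1)\phi_i\}$ for one non-zero $\phi_i$. Otherwise let $\Phi=\{(\gamma_1-1)\phi_i,(\gamma_1-1)\phi_{i'}\}$ with $\phi_i,\phi_{i'}$ as in (b).

\subsection{Splitting the series}\label{sec:split}
For a word $\mathbf w=w_1\dots w_k$, write $f_{\mathbf w}=f_{w_1}\circ\dots\circ f_{w_k}$ and $\gamma_{\mathbf w}=\gamma_{w_1}\cdots\gamma_{w_k}$. Choose words $\mathbf m_l$ whose ratios $e_l=\gamma_{\mathbf m_l}$ form a basis of $\K$ over $\Q$. The words $\mathbf m_l1i$ and $\mathbf m_li1$ have equal ratios, and their translations differ by $e_l(\gamma_1-1)\phi_i$. Appending copies of the letter $1$ does not affect this. So there is $k_1$ with the following property:
\begin{equation}\label{eq:pairs}
\parbox{0.82\textwidth}{for every $l$ and every $\varphi\in\Phi$, there are two words of length $k_1$ with equal ratios whose translations differ by $e_l\varphi$.}
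\end{equation}

Let $k$ be a large integer. Cut the random sequence $i_1i_2\dots$ into words $\mathbf u_1\mathbf w_1\mathbf u_2\mathbf w_2\dots$, where $|\mathbf u_j|=k_1$ and $|\mathbf w_j|=k$. We call $\mathbf u_j\mathbf w_j$ the $j$-th \emph{step}. Put
$$\rho_j=\gamma_{\mathbf u_j}\gamma_{\mathbf w_j},\qquad R_j=\rho_1\cdots\rho_j,\qquad\kappa=(k+k_1)\chi=-\E\log|\rho_1| .$$
The image of $0$ under the composition of the first $n$ steps is $X_n=U_n+Y_n$, where
$$U_n=\sum_{j=1}^nR_{j-1}f_{\mathbf u_j}(0),\qquad Y_n=\sum_{j=1}^nR_{j-1}\gamma_{\mathbf u_j}f_{\mathbf w_j}(0).$$
The limit $X=\lim X_n$ has law $\nu$. Let $\G_j$ be the $\sigma$-algebra generated by the ratios $\gamma_{\mathbf u_t},\gamma_{\mathbf w_t}$ with $t\le j$, and let $\G=\G_\infty$. Given $\G$, all the summands of $U_n$ and $Y_n$ are independent.

The composition of $m$ steps is determined by $Y_m$, the words $\mathbf u_j$ and the ratios $\gamma_{\mathbf w_j}$. Therefore
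$$H(Y_m|\G)\ge m\big((k+k_1)h-k_1\log b-b\log(k+1)\big).$$
As $h>d\chi$, we can fix $k$ so that $\kappa\ge1$ and
\begin{equation}\label{eq:super}
H(Y_m|\G)\ge d(\kappa+2)m\qquad\text{for all }m.
\end{equation}
If $\F=\C$, we also arrange that $\rho_1\notin\R$ with positive probability. This is possible because two consecutive powers of a non-real number cannot both be real.

The possible values of $\rho_1$ generate a group $\Gamma$ of rank at least $2$. Fix $B>1$ with $B^{-1}\le|\rho_1|\le B$. Finally, $\E|\rho_1|^t<1$ for small $t>0$, which implies
\begin{equation}\label{eq:moment}
\E\log(1+|X_n|)+\E\log(1+|Y_n|)\le C\qquad\text{for all }n.
\end{equation}

\section{Full dimension of the conditional measures}\label{sec:flat}
The aim of this section is the following.

\begin{proposition}\label{prop:flat}
There are $\G$-measurable random measures $\mu_n$, bounded above by the conditional law of $Y_n$ given $\G$, such that $\E\mu_n(\F)\to1$ and
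$$\sup_{\xi_0}\int_{B(\xi_0,e^{\kappa n})}|\widehat{\mu_n}|^2\le e^{o(n)},$$
where the term $o(n)$ is not random.
\end{proposition}

We first extract one fair sign from a block of steps.

\begin{lemma}\label{lem:sign}
There is $D$ such that for all large $m$ there is $s(m)\in[(\kappa+1)m,Dm]$ with the following property. On an extension of the probability space, $Y_m=\overline Y+\epsilon y$, where $\epsilon=\pm1$ is a fair sign independent of $(\G,\overline Y,y)$, and
$$|y|\le e^{-s(m)},\qquad\E|y|^2\ge c\,e^{-2s(m)}.$$
\end{lemma}
\begin{proof}
Let $\mathcal D_l$ be the partition of $\F$ into dyadic cubes of side $2^{-l}$, and let $l_0=\lceil(\kappa+1)m/\log2\rceil$. By \eqref{eq:moment}, $H(Y_m,\mathcal D_{l_0})\le d(\kappa+1)m+C$. Possible values of $Y_m$ lie in $V$, and their coordinates have a common denominator and numerators of size at most $e^{Cm}$. By (H2), they are separated by $\mathcal D_{l_1}$ for some $l_1\le Cm$. So \eqref{eq:super} gives $H(Y_m,\mathcal D_{l_1}|\mathcal D_{l_0},\G)\ge m/2$. Hence, for fixed $M$ and large $m$, there is $l\in[l_0,l_1]$ with
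$$H(Y_m,\mathcal D_{l+M}|\mathcal D_l,\G)\ge c_0M,$$
where $c_0>0$ does not depend on $M$.

Condition on $\G$ and on the cube of $\mathcal D_l$ containing $Y_m$, and let $Y'$ be a conditionally independent copy of $Y_m$. Let $q$ be the conditional probability that $|Y_m-Y'|>2^{-l-M}$. Some ball of radius $2^{-l-M}$ has conditional mass at least $1-q$. So the conditional entropy of $\mathcal D_{l+M}$ is at most $C+qdM\log2$. Taking expectations and fixing $M$ large, we get $\E q\ge c$.

Now take an independent fair sign $\epsilon$ and put
$$\overline Y=\tfrac12(Y_m+Y'),\qquad y=\tfrac\epsilon2(Y_m-Y'),\qquad s(m)=l\log2 .$$
Since $Y_m$ and $Y'$ are exchangeable given $\G$, the sign $\epsilon$ is independent of $(\G,\overline Y,y)$.
\end{proof}

\begin{lemma}\label{lem:entropy}
$\E\,\hh_{\kappa n}(Y_n|\G)\ge-o(n)$.
\end{lemma}
\begin{proof}
Fix $\eps>0$ and a large integer $q$, and put $\theta=q^{-2/5}$. Choose large integers $m_1,\dots,m_q$, depending on $q$, with $m_i\ge2Dm_{i+1}$. We claim that
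\begin{equation}\label{eq:tau}
\E\,\tau_s(Y_n|\G)\le Cq^{-1/10}+o(1)\quad\text{uniformly for }Dm_1\le s\le(1-\eps)\kappa n .
\end{equation}

We select $q$ disjoint blocks of steps. Put $t_0=0$. Given $t_{i-1}$, let $t_i'$ be the first time $j\ge t_{i-1}$ with
$$|R_j|e^{-s(m_i)}\le\theta e^{-s}/B .$$
Toss a fair coin to choose $t_i''\in\{t_i',t_i'+1\}$. The $i$-th block consists of the $m_i$ steps after $t_i''$, and $t_i=t_i''+m_i$. This block contributes $R_{t_i''}$ times a copy of $Y_{m_i}$ that is independent of the past. By Lemma \ref{lem:sign}, it contains a summand $\epsilon_iy_i$ with $|y_i|\le\theta e^{-s}$.

Call $i$ \emph{regular} if $t_i'>t_{i-1}$. In that case $|R_{t_i'}|e^{-s(m_i)}\ge\theta e^{-s}/B^2$. Viewing $y_i$ as a vector in $\R^d$, we then have
\begin{equation}\label{eq:cov}
\E[\,y_iy_i^{\mathsf T}\mid\text{the past at time }t_i']\ge c\,\theta^2e^{-2s}\,\mathrm{Id}.
\end{equation}
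For $d=2$ this uses the coin: the skipped step has a non-real ratio with positive probability.

The index $1$ is regular, as $s\ge Dm_1$. If $m_q$ is large enough, then with probability at least $1-1/q$ the ratio of the $i$-th block has modulus at least $e^{-(\kappa+1/4)m_i}$ for every $i$. On this event a regular index $i$ has $|R_{t_i}|\ge e^{-s+m_i/2}$, and this makes $i+1$ regular. So all indices are regular and $|R_{t_q}|\ge e^{-s}$. By the strong law of large numbers, the last inequality implies $t_q\le n$, outside an event of probability $o(1)$.

Apply Chebyshev's inequality to the martingale obtained by centring $\sum y_iy_i^{\mathsf T}$. With \eqref{eq:cov} it shows that, with probability $1-C/q-o(1)$,
$$t_q\le n\qquad\text{and}\qquad\sum_iy_iy_i^{\mathsf T}\ge c\,q^{1/5}e^{-2s}\,\mathrm{Id}.$$
Suppose this holds, and condition on $\G$, the coins, the summands outside the blocks, and the variables $\overline Y,y$ of each block. Then $Y_n$ is a constant plus $\sum\epsilon_iy_i$, with independent fair signs $\epsilon_i$. Replace these signs one at a time by standard real Gaussians. By Taylor's formula for $\nabla G_s$ in $L^1$, this changes $\tau_s$ by at most $C\sum|e^sy_i|^3\le Cq^{-1/5}$. The resulting Gaussian vector has $\tau_s\le Cq^{-1/10}$. Convexity of $\tau_s$ now gives \eqref{eq:tau}.

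By Lemma \ref{lem:smooth}(2), and since $q$ and $\eps$ are arbitrary, $\int_0^{\kappa n}\E J_s(Y_n|\G)\,ds=o(n)$. The lemma follows from Lemma \ref{lem:smooth}(1), because $\hh_0\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $\mu$ be the conditional law of $Y_n$ given $\G$. Put $\varrho=\mu*G_{\kappa n}$ and $W=Y_n+e^{-\kappa n}Z$. With $w(x)=(1+|x|)^{-3}$, we have by \eqref{eq:moment}
$$\E\log^+\frac1{\varrho(W)}\le\E\frac{w(W)}{\varrho(W)}+\E\log\frac1{w(W)}\le C .$$
So Lemma \ref{lem:entropy} gives $\E\log^+\varrho(W)=o(n)$.

Consider a grid of cubes of side $e^{-\kappa n}$. If $Y_n$ lies in the cube $I$ and $|Z|\le1$, then $\varrho(W)\ge c\,e^{d\kappa n}\mu(I)$. By Markov's inequality, there are numbers $\eps_n\to0$ such that, with probability $1-o(1)$, the cube containing $Y_n$ satisfies $\mu(I)\le e^{\eps_nn-d\kappa n}$. Let $\mu_n$ be the restriction of $\mu$ to the cubes with this property, and apply Lemma \ref{lem:L2}.
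\end{proof}

\section{The breaks of a fixed frequency}\label{sec:fixed}

\subsection{Breaks, clusters and the penalty}
Let $\mathcal L=\{\alpha\in\K:\operatorname{Tr}_{\K/\Q}(\alpha e_l)\in\Z\text{ for all }l\}$. It is a lattice in $\K\otimes\R=\prod_{v|\infty}\K_v$. For $\zeta\in\F$, let $\iota(\zeta)\in\K\otimes\R$ have coordinate $\zeta$ at $v_0$ and $0$ elsewhere. Let $[\zeta]$ be the element of $\mathcal L$ such that $\operatorname{Tr}_{\K/\Q}([\zeta]e_l)$ is the integer nearest to $\tr(\zeta e_l)$ for every $l$, with ties rounded up. Put
$$\|\zeta\|=\max_l\operatorname{dist}(\tr(\zeta e_l),\Z).$$
The distance between $\iota(\zeta)$ and $[\zeta]$ is at most $C\|\zeta\|$. In particular, there are constants $B_v$ such that
\begin{equation}\label{eq:round}
|\zeta-[\zeta]|\le C,\qquad|[\zeta]|_v\le B_v\quad\text{for }v\ne v_0 .
\end{equation}

Fix $\zeta\in\F$. For $j\ge0$ put $\alpha_j=[\zeta R_j]$ and $A_j=\alpha_j/R_j\in\K$. For $j\ge1$ put
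$$\delta_j=\alpha_j-\rho_j\alpha_{j-1}=R_j(A_j-A_{j-1}).$$
This number lies in a fixed lattice, and its size in $\K\otimes\R$ is at most $C(\|\zeta R_{j-1}\|+\|\zeta R_j\|)$. So $\delta_j$ lies in a fixed finite set $\mathcal E$, and there is $\eps_0>0$ such that
\begin{equation}\label{eq:break}
\delta_j\ne0\quad\Longrightarrow\quad\max\{\|\zeta R_{j-1}\|,\|\zeta R_j\|\}\ge\eps_0 .
\end{equation}

We call $j$ a \emph{break} of $\zeta$ if $\delta_j\ne0$. The successive breaks $\sigma_1<\sigma_2<\dots$ are stopping times for $(\G_j)$. We put $\sigma_0=0$, and $\sigma_i=\infty$ if there are fewer than $i$ breaks. Given an integer $L$, an \emph{$L$-cluster} is a maximal set of consecutive breaks whose successive differences are at most $L$. It is \emph{null} if $\sum\delta_j/R_j=0$, the sum being over the cluster.

For a frequency $\xi\in\F$, let $N(\xi)$ be the number of breaks in $[1,n]$, and let $N_L(\xi)$ be the number of non-null $L$-clusters contained in $[1,n]$. Both numbers are summed over $\zeta=\xi\varphi$ with $\varphi\in\Phi$. Let $\widehat{U_n}$ be the Fourier transform of the conditional law of $U_n$ given $\G$.

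\begin{proposition}\label{prop:fixed}
There is $\eta>0$ with the following property. For every $K>0$ there is $L$ such that the penalty
$$\Pi(\xi)=\eta N(\xi)+KN_L(\xi)$$
satisfies $\E\big[|\widehat{U_n}(\xi)|^2e^{\Pi(\xi)}\big]\le Ce^{2K}$ for all $n$ and all $\xi\in\F$.
\end{proposition}

The point is that $K$ can be arbitrarily large while $\eta$ stays fixed. The reason is that two long intervals without breaks are rarely separated by a small non-null cluster.

\subsection{A hitting estimate}
In this subsection and the next, $v=v_+$. The following lemma is the only place where the rank of $\Gamma$ is used.

\begin{lemma}\label{lem:hit}
For every $\eps>0$ and every finite set $\mathcal Y\subset\K\setminus\{0\}$, there are $\ell$ and $\theta>0$ such that for all $A\in\K$
$$\PP\big(|AR_j+y|_v\le\theta\text{ for some }j\ge\ell\text{ and some }y\in\mathcal Y\big)\le\eps .$$
\end{lemma}
\begin{proof}
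By a union bound and rescaling, we may take $\mathcal Y=\{-1\}$ and $A\ne0$. Put
$$E=\{g\in\Gamma:|Ag-1|_v\le\theta\},\qquad W(x)=\sum_{j\ge0}\PP(xR_j\in E)\quad(x\in\Gamma).$$
Then $\E W(xR_t)=\sum_{j\ge t}\PP(xR_j\in E)$. It suffices to make $\E W(R_\ell)$ small.

The real random walk $\log|R_j|_v$ has positive drift. So its expected number of visits to any interval of length $4$ is at most some constant $C_0$. In particular $W\le C_0$ if $\theta$ is small.

Let $q$ be large. Since $\Gamma$ has rank at least $2$, it contains distinct elements $g_1,\dots,g_q$ with $|\log|g_i|_v|\le1$. Every quotient of two elements of $E$ is within $O(\theta)$ of $1$ at the place $v$. So, if $\theta$ is small in terms of the $g_i$, the sets $g_i^{-1}E$ are disjoint. They all lie in $\{g:|\log|Ag|_v|\le2\}$. Therefore
\begin{equation}\label{eq:green}
\sum_{i=1}^qW(g_i)\le C_0 .
\end{equation}

Suppose that $\rho_1$ takes the value $\rho$ with probability $\pi>0$, and let $n_\rho$ count the indices $j\le t+1$ with $\rho_j=\rho$. The law of $\rho R_t$ is the law of $R_{t+1}$ under the density $n_\rho/((t+1)\pi)$. This density tends to $1$ in $L^1$ as $t\to\infty$. Every $g_i$ is a product of such values $\rho$ and their inverses. Hence there are integers $r_i$ such that the total variation distance between the laws of $g_iR_{\ell+r_i}$ and $R_\ell$ tends to $0$ as $\ell\to\infty$. Thus, uniformly in $A$,
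$$W(g_i)\ge\E W(g_iR_{\ell+r_i})\ge\E W(R_\ell)-o(1).$$
By \eqref{eq:green}, $\E W(R_\ell)\le C_0/q+o(1)$.
\end{proof}

\subsection{Small clusters are rare}
Given $L$ and $M$, let $E_i$ be the event that for some $m\in\{1,\dots,M\}$ we have $\sigma_{i+m}<\infty$ and
$$\sigma_{i+1}-\sigma_i>L,\qquad\sigma_{i+m+1}-\sigma_{i+m}>L,\qquad A_{\sigma_{i+m}}\ne A_{\sigma_i}.$$
This event is $\G_{\sigma_{i+M+1}}$-measurable.

\begin{lemma}\label{lem:event}
For all $M$ and $\eps>0$ there is $L$ such that $\PP(E_i|\G_{\sigma_i})\le\eps$ on $\{\sigma_i<\infty\}$, for every $i$ and every $\zeta$.
\end{lemma}
\begin{proof}
By the strong Markov property, after replacing $\zeta$ by $\zeta R_{\sigma_i}$, we may take $i=0$. Let $B_1\ge1$ be an upper bound for $|\rho_1|_v^{-1}$.

We choose $\ell_1<\dots<\ell_M=L$ inductively. Given the earlier values, put $s_g=1+\ell_1+\dots+\ell_{g-1}$. Let $\mathcal Y_g$ be the finite set of non-zero numbers
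$$\sum_{t=1}^{s}\frac{\delta'_t}{\rho'_1\cdots\rho'_t},\qquad s\le s_g,$$
where $\delta'_t\in\mathcal E$ and the $\rho'_t$ are possible values of $\rho_1$. Apply Lemma \ref{lem:hit} to $\mathcal Y_g$ and $\eps/2M$, obtaining $\ell$ and $\theta_g$. Take $\ell_g\ge\ell$ so large that
$$\PP\big(|R_{\ell_g}|_v<B_vB_1^{s_g}/\theta_g\big)\le\eps/2M^2 .$$
Then, outside an event of probability $\eps$, the following hold for all $g,m\le M$:
\begin{gather}
|A_0R_j+y|_v>\theta_g\quad\text{for all }j\ge L\text{ and }y\in\mathcal Y_g,\label{eq:miss}\\
|R_{\sigma_m+\ell_g}/R_{\sigma_m}|_v\ge B_vB_1^{s_g}/\theta_g\quad\text{if }\sigma_m<\infty.\label{eq:grow}
\end{gather}
We show that these are incompatible with $E_0$.

Suppose that $E_0$ occurs, with index $m$. Let $m_0<m$ be the largest index with $A_{\sigma_{m_0}}=A_0$. Let $g\ge1$ be the least index with $\sigma_{m_0+g+1}-\sigma_{m_0+g}>\ell_g$. Then $g\le m-m_0$. Put $j=\sigma_{m_0+1}-1$ and $j'=\sigma_{m_0+g}$. We have
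$$j\ge L,\qquad j'-j\le s_g,\qquad A_j=A_0\ne A_{j'}=A_{j'+\ell_g}.$$
Hence $y=(A_{j'}-A_0)R_j$ belongs to $\mathcal Y_g$, and
$$A_0R_j+y=A_{j'}R_j=\alpha_{j'+\ell_g}\cdot\frac{R_j}{R_{j'}}\cdot\frac{R_{j'}}{R_{j'+\ell_g}} .$$
By \eqref{eq:round} and \eqref{eq:grow}, the right side has absolute value at most $\theta_g$ at $v$. This contradicts \eqref{eq:miss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
We have $\widehat{U_n}(\xi)=\prod_{j=1}^ng_j(\xi R_{j-1})$, where $g_j$ is the Fourier transform of the law of $f_{\mathbf u_j}(0)$ given $\gamma_{\mathbf u_j}$. The random function $g_j$ is independent of $\G_{j-1}$. By \eqref{eq:pairs},
$$\E|g_j(\zeta)|^2\le1-c\max_{\varphi\in\Phi}\|\zeta\varphi\|^2 .$$
Let $w$ be the number of $j\in[0,n)$ with $\max_\varphi\|\xi\varphi R_j\|\ge\eps_0$. Conditioning step by step, we get $\E[|\widehat{U_n}(\xi)|^2e^{24\eta w}]\le1$ for a small constant $\eta>0$. By \eqref{eq:break}, $N(\xi)\le4w+2$. So
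\begin{equation}\label{eq:paid}
\E\big[|\widehat{U_n}(\xi)|^2e^{6\eta N(\xi)}\big]\le C .
\end{equation}

Given $K$, choose an integer $M\ge K/\eta$. Then choose $\eps>0$ with
$$1+\eps e^{4(M+1)K}\le e^{4(M+1)\eta},$$
and take $L$ from Lemma \ref{lem:event}. For $\varphi\in\Phi$, use the breaks of $\xi\varphi$ to define
$$\Xi_\varphi=\sum_{i\ge1:\ \sigma_i\le n}(K1_{E_i}-\eta).$$
Split this sum into $M+1$ parts according to the residue of $i$ modulo $M+1$. Within one part, each term is determined by the time the next one starts. So, by Lemma \ref{lem:event} and the choice of $\eps$, the exponential of $4(M+1)$ times each part has expectation at most $1$. H\"older's inequality gives $\E e^{4\Xi_\varphi}\le1$.

Consider a non-null $L$-cluster in $[1,n]$ which is not the first cluster. Either it has more than $M$ breaks, or $E_i$ occurs, where $\sigma_i$ is the last break before it. Therefore
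$$KN_L(\xi)\le2K+\eta N(\xi)+K\sum_\varphi\sum_{i\geq 1:\ \sigma_i\le n}1_{E_i},$$
and so $\Pi(\xi)\le2K+3\eta N(\xi)+\sum_\varphi\Xi_\varphi$. Since $|\widehat{U_n}|\le1$ and $\#\Phi\le2$, the proposition follows from \eqref{eq:paid} and H\"older's inequality with exponents $2,4,4$.
\end{proof}

\section{Counting frequencies}\label{sec:count}
We now fix the ratios and let the frequency vary. Let $C_1$ be a large integer, to be chosen in Lemma \ref{lem:window} in terms of the system alone. For positive integers $P$ and $u$, put
$$\Theta=C_1^P,\qquad n=\Theta u .$$
We keep $P$ fixed and let $u\to\infty$. The $P$ \emph{windows} $(n-C_1^iu,\,n-C_1^{i-1}u]$, $1\le i\le P$, are disjoint subsets of $[1,n]$.

Let $\Omega_n\in\G$ be the event that
$$\big|\log|R_j|_v-j(k+k_1)\lambda_v\big|\le u\qquad(0\le j\le n)$$
for $v=v_0$ and, in case (a) of Lemma \ref{lem:places}, for $v=v_-$. By the law of large numbers, $\PP(\Omega_n)\to1$.

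\begin{proposition}\label{prop:count}
Let $K>0$, and let $\Pi$ be the penalty of Proposition \ref{prop:fixed}. If $P$ is large in terms of $K$, then on $\Omega_n$
$$\int_{|\xi|\le e^{\kappa(n+u)}}|\widehat{\mu_n}(\xi)|^2e^{-\Pi(\xi)}\,d\xi\le\exp\big(2ne^{-KP}+o(n)\big),$$
where the term $o(n)$ is not random.
\end{proposition}

The proof rests on the fact that the breaks in any single window locate the frequency.

\begin{lemma}\label{lem:window}
Let $C_1$ and $u$ be large, and suppose that $\Omega_n$ occurs. Let $(a,a']$ be a window and let $|\xi|,|\xi'|\le e^{\kappa(n+u)}$. If for each $\varphi\in\Phi$ the quantity $A_{a'}-A_a$ is the same for $\xi\varphi$ and $\xi'\varphi$, then $|\xi-\xi'|\le Ce^{\kappa n}$.
\end{lemma}
\begin{proof}
Write $a'=n-t$ and $a=n-C_1t$, where $t\ge u$. Put
$$\Delta_\varphi=[\xi\varphi R_{a'}]-[\xi'\varphi R_{a'}]\in\mathcal L .$$
By \eqref{eq:round} and the definition of $\Omega_n$, all archimedean absolute values of $\Delta_\varphi$ are at most $e^{Ct}$, with $C$ independent of $C_1$. The hypothesis says that
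\begin{equation}\label{eq:Delta}
\Delta_\varphi=\big([\xi\varphi R_a]-[\xi'\varphi R_a]\big)\,R_{a'}/R_a .
\end{equation}

Suppose that case (a) of Lemma \ref{lem:places} holds. By \eqref{eq:Delta} and \eqref{eq:round},
$$|\Delta_\varphi|_{v_-}\le C|R_{a'}/R_a|_{v_-}\le Ce^{-c(C_1-1)t+2u}.$$
If $\Delta_\varphi\ne0$, the product formula gives $|\Delta_\varphi|_{v_-}\ge e^{-Ct}$. So $\Delta_\varphi=0$ when $C_1$ is large.

Otherwise $\Phi=\{\varphi,\varphi'\}$. By \eqref{eq:Delta} and \eqref{eq:round},
$$|\Delta_\varphi-(\xi-\xi')\varphi R_{a'}|\le C|R_{a'}/R_a|,$$
and likewise for $\varphi'$. Hence
$$|\Delta_\varphi\varphi'-\Delta_{\varphi'}\varphi|\le C|R_{a'}/R_a|\le Ce^{-\kappa(C_1-1)t+2u}.$$
The number $\Delta_\varphi\varphi'-\Delta_{\varphi'}\varphi$ is an integer combination of fixed elements of $V$, with coefficients at most $e^{Ct}$. By (H2) it vanishes when $C_1$ is large. As $\varphi$ and $\varphi'$ are independent over $\K$, again $\Delta_\varphi=0$.

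In both cases $|(\xi-\xi')R_{a'}|\le C$. Finally, $|R_{a'}|\ge e^{-\kappa(n-u)-u}\ge e^{-\kappa n}$, because $\kappa\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Fix a window $(a,a']$, a frequency $\xi$ and $\varphi\in\Phi$. Among the breaks of $\xi\varphi$ in the window, discard those that belong to a null $L$-cluster contained in the window. The remaining breaks form \emph{chains}, each of which is the intersection of a cluster with the window. Apart from at most two, the chains are non-null clusters contained in the window. The sum of $\delta_j/R_j$ over all chains equals $A_{a'}-A_a$.

The \emph{code} of $\xi$ in the window lists, for each $\varphi\in\Phi$, these chains together with their labels $\delta_j$. By Lemma \ref{lem:window}, the frequencies $|\xi|\le e^{\kappa(n+u)}$ with a given code lie in a ball of radius $Ce^{\kappa n}$. By Proposition \ref{prop:flat}, the integral of $|\widehat{\mu_n}|^2$ over such a ball is at most $e^{o(n)}$.

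Put $z=(2L\,\#\mathcal E)^{-1}$. Give a labelled chain with $l$ breaks the weight $e^{-KP}z^l$, and give a code the product of the weights of its chains. There are at most $L^{l-1}(\#\mathcal E)^l$ labelled chains with $l$ breaks and a given first break. So the chains with a given first break have total weight at most $e^{-KP}$. The total weight of all codes in one window is therefore at most
$$(1+e^{-KP})^{2n}\le\exp(2ne^{-KP}).$$

Let $W_i(\xi)$ be the weight of the code of $\xi$ in the $i$-th window. The windows are disjoint, so
$$\frac1P\sum_{i=1}^P\log\frac1{W_i(\xi)}\le\frac{\log(1/z)}PN(\xi)+KN_L(\xi)+4KP .$$
If $P\ge\eta^{-1}\log(1/z)$, the right side is at most $\Pi(\xi)+4KP$. Hence
$$e^{-\Pi(\xi)}\le e^{4KP}\sum_{i=1}^PW_i(\xi).$$
Multiply by $|\widehat{\mu_n}(\xi)|^2$ and integrate, splitting the $i$-th term according to the code in the $i$-th window. The result is at most $Pe^{4KP}\exp(2ne^{-KP}+o(n))$. As $K$ and $P$ are fixed, the proposition follows.
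\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

\subsection{Smoothness of one block}
\begin{proposition}\label{prop:block}
Let $A>0$, and let $P$ be large in terms of $A$. For all large $u$ there is $s_*\in[\kappa(n+u/2),\kappa(n+u)]$ such that
$$\E\,\tau_{s_*}(X_n|R_n)\le C\Theta^{-A-1}.$$
The constant $C$ does not depend on $A$ or $P$.
\end{proposition}
\begin{proof}
Take $K=(2A+3)\log C_1$, so that $ne^{-KP}=u\Theta^{-2A-2}$. Put $s_1=\kappa(n+u/2)$ and $s_2=\kappa(n+u)$. Define
$$\overline\mu=\E\big[1_{\Omega_n}\,\mu_n*\operatorname{law}(U_n|\G)\big].$$
This measure is bounded above by the law of $X_n$, and its mass is $1-o(1)$. By the Cauchy--Schwarz inequality,
$$|\widehat{\overline\mu}(\xi)|^2\le\E\big[|\widehat{U_n}(\xi)|^2e^{\Pi(\xi)}\big]\cdot\E\big[1_{\Omega_n}|\widehat{\mu_n}(\xi)|^2e^{-\Pi(\xi)}\big].$$
Bound the first factor by Proposition \ref{prop:fixed}. Then integrate over $|\xi|\le e^{s_2}$ and apply Proposition \ref{prop:count}. With Lemma \ref{lem:L2} we obtain
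$$\|\overline\mu*G_{s_2}\|_2^2\le\exp\big(2u\Theta^{-2A-2}+o(u)\big).$$

A probability density $\varrho$ has entropy at least $-\log\|\varrho\|_2^2$. Also, every random variable satisfies $\hh_{s_2}\ge-ds_2$. We apply the first bound to the normalization of $\overline\mu$, and the second to the rest of the law of $X_n$, which has mass $o(1)$. Concavity of entropy gives
$$\hh_{s_2}(X_n)\ge-2u\Theta^{-2A-2}-o(u).$$
Since $R_n$ takes only polynomially many values, conditioning on it lowers the mean entropy by $O(\log n)$. On the other hand, $\E\,\hh_{s_1}(X_n|R_n)\le\hh_{s_1}(X_n)\le C$ by \eqref{eq:moment}. So Lemma \ref{lem:smooth}(1) yields
$$\int_{s_1}^{s_2}\E J_s(X_n|R_n)\,ds\le2u\Theta^{-2A-2}+o(u).$$
The interval has length $\kappa u/2$. Hence, for large $u$, it contains a point $s_*$ with $\E J_{s_*}(X_n|R_n)\le C\Theta^{-2A-2}$. It remains to use $\tau_{s_*}\le J_{s_*}^{1/2}$.
\end{proof}

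\subsection{The proof of Theorem A}
\begin{proof}[Proof of Theorem A]
Put $\overline\beta(s)=\sup_{s'\ge s}\beta_{s'}(X)$. Fix $A>0$, and let $P,u,n,s_*$ be as in Proposition \ref{prop:block}.

Let $s\ge\kappa(n+u)$, and let $t$ be the first time with $s+\log|R_t|\le s_*$. This is an almost surely finite stopping time, and
$$s_*-\log B\le s+\log|R_t|\le s_* .$$
By the strong Markov property,
$$X=X_t+R_tX_n'+R_tR_n'X'',$$
where $(X_n',R_n')$ is a copy of $(X_n,R_n)$ and $X''$ is a copy of $X$. They are independent of each other and of the first $t$ steps.

Condition on the first $t$ steps and on $R_n'$. Parts (3)--(5) of Lemma \ref{lem:smooth} give
$$\beta_s(X)\le\E\Big[\min\big\{1,\,C\tau_{s_*}(X_n'|R_n')\big\}\,\beta_{s+\log|R_tR_n'|}(X)\Big].$$
Now $s+\log|R_tR_n'|\ge\kappa u/2-\log B+(\kappa n+\log|R_n'|)$. By Hoeffding's inequality, this is at least $\kappa u/4$ outside an event of probability $e^{-c'u}$, where $c'>0$ depends on $P$. Since $n+u\le2\Theta u$, Proposition \ref{prop:block} gives, for all large $u$,
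$$\overline\beta(2\Theta\kappa u)\le C\Theta^{-A-1}\,\overline\beta(\kappa u/4)+e^{-c'u}.$$
Fix $P$ so large that $C\Theta^{-A-1}\le\frac12(8\Theta)^{-A}$, and iterate along $u=(8\Theta)^lu_0$. We conclude that
\begin{equation}\label{eq:decay}
\overline\beta(s)=O(s^{-A})\qquad\text{for every }A>0 .
\end{equation}

Take a Littlewood--Paley decomposition $\nu=\sum_{s\ge0}\nu*\psi_s$, with $s$ an integer. Here $\psi_0$ is a Schwartz function, and for $s\ge1$ the $\psi_s$ are $L^1$-normalized dilates of one Schwartz function, with spectrum in $\{e^{s-1}\le|\xi|\le e^{s+1}\}$. For $s\geq1$, duality gives
$$\|\nu*\psi_s\|_1=\sup_{\|F\|_\infty\le1}|(F*\psi_s)*\nu(0)|\le C\beta_s(X).$$
By \eqref{eq:decay} the series converges in $L^1$, so $\nu$ has a density $g$. Moreover, for every $s_0\ge1$,
$$\|g(\cdot+y)-g\|_1\le C|y|e^{s_0}+C\sum_{s>s_0}\overline\beta(s).$$
Taking $s_0=\frac12\log(1/|y|)$ and using \eqref{eq:decay} completes the proof.
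\end{proof}

\end{document}
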